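\documentclass[12pt, a4paper, parskip=half, abstracton]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{kor}[theorem]{Corollary}
\newtheorem{ddd}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{ex}[theorem]{Example}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\bs}{\mathbin{\natural}}
\title{Finite covers of surfaces stabilise in logarithmic genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that connected $G$-covers of a surface of genus $g$ are classified by $H_2(G)$ as soon as $g$ exceeds a constant multiple of $\log|G|$. This is optimal up to the constant. The $k$-th homology of their mapping class groups is stable once $g$ exceeds a constant multiple of $(k+1)\log|G|$. The earlier ranges were linear in $|G|$. The same method proves the Putman--Wieland conjecture for all covers of degree at most $2^{(g-135)/120}$.
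\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Finite covers of surfaces underlie the moduli spaces of curves with symmetries, many finite index subgroups of mapping class groups, and the statistics of finite covers of $3$-manifolds. For a fixed finite group $G$, the moduli spaces of $G$-covers become much simpler when the genus of the base is large. Their components can be listed (\cite{Liv85,DT06}), their homology stabilises (\cite{Put23}), and their monodromy is arithmetic (\cite{GLLM15,Loo}). This paper is about how large the genus has to be.

All of these results rest on finding handles over which the cover is trivial. Let $\Sigma_g^1$ be a compact oriented surface of genus $g$ with one boundary component. A \emph{$G$-marking of genus $g$} is a homomorphism $\mu\colon\pi_1(\Sigma_g^1)\to G$. Its \emph{stabilisation} $\mu^+$ is the marking of genus $g+1$ obtained by adding a one-holed torus on which $\mu^+$ is trivial. We say that a marking \emph{has a trivial handle} if it is a stabilisation up to the action of the mapping class group. Put
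$$c(G):=\inf\{c\geq 2 \mid \text{every $G$-marking of genus at least $c$ has a trivial handle}\}.$$

For abelian $G$ one can use symplectic linear algebra, and both $c(G)$ and Putman's stable range are controlled by the number of generators of $G$ (\cite{Put23}). Much less is known for other groups. Dunfield and Thurston bounded $c(G)$ by $|G|+1$ using the pigeonhole principle. Combining this with a theorem of Livingston, they showed that connected $G$-covers of a closed surface are classified by their class in $H_2(G;\Z)$ in all sufficiently large genera (\cite[Sec.~6]{DT06}). Putman proved stability in homological degree $k$ for $g$ of the order of $|G|(k+1)$. To our knowledge, no general bound better than linear in $|G|$ has appeared, while the evident lower bounds are logarithmic. We close this gap.

\begin{theorem}\label{A}
Let $G$ be a finite group.
\begin{enumerate}
\item We have $c(G)\leq 80\log_2|G|+90$.
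\item Let $\Sigma_g$ be a closed surface of genus $g\geq160\log_2|G|+180$. Then $\mu\mapsto\mu_*[\Sigma_g]$ is a bijection from the set of mapping class group orbits of epimorphisms $\pi_1(\Sigma_g)\to G$ to $H_2(G;\Z)$.
\end{enumerate}
For $G=(\Z/2)^r$ we have $c(G)>\log_2|G|$, and the map in (2) is not surjective when $g<\log_2|G|$.
\end{theorem}

In higher degrees we obtain the following. Write $\Gamma(\mu)$ for the stabiliser of $\mu$ in the mapping class group of $\Sigma_g^1$.

\begin{theorem}\label{B}
Let $G$ be a group with $c(G)<\infty$, and let $\mu$ be a $G$-marking of genus $g$. The map
$$H_k(\Gamma(\mu);\Z)\to H_k(\Gamma(\mu^+);\Z)$$
is an isomorphism if $g\geq(c(G)+1)(k+2)$. For finite $G$, this holds whenever $g\geq(80\log_2|G|+91)(k+2)$.
\end{theorem}

The hypothesis also holds for all virtually polycyclic groups (Proposition \ref{extension}).

Our method does not need the cover to be Galois, and this has consequences for a conjecture of Putman and Wieland \cite{PW13}. Let $\widetilde S\to S$ be a connected branched cover of closed surfaces, with $S$ of genus $g\geq3$. The conjecture says that the lifts of homeomorphisms of $S$ preserving the branch locus have no non-zero finite orbit on $H_1(\widetilde S;\mathbb Q)$. It is closely tied to Ivanov's question of whether finite index subgroups of mapping class groups have finite abelianisation. It is known for abelian covers, for covers with a trivial handle (\cite{Loo}), and for covers satisfying a spectral condition (\cite{MT24}). The best bound in terms of the degree alone that we know of is due to Landesman and Litt \cite{LL24}. Their theorem applies to covers of degree at most $g$ and to Galois covers of degree less than $g^2$. We replace these bounds by an exponential one.

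\begin{theorem}\label{C}
Let $\widetilde S\to S$ be a connected cover of degree $n$, possibly branched, of an oriented surface of finite type and genus
$$g\geq120\log_2n+135.$$
Then $H_1(\widetilde S;\Z)$ is generated by degree one lifts of non-separating simple closed curves. If $S$ is closed, the Putman--Wieland conjecture holds for this cover.
\end{theorem}

The bound does not depend on the number of punctures or branch points. The first assertion cannot go beyond exponential degree, since the mod $2$ homology cover of a closed surface has degree $4^g$ and contains no such lifts. We also obtain arithmeticity of the monodromy in logarithmic genus (Corollary \ref{arithmetic}), and an exponential lower bound in a problem of Livingston (Corollary \ref{livingston}).

The strategy has a parallel in Nadig's work on symmetric bilinear forms \cite{Nad}. He attaches to a form its \emph{parity}, the set of values $\lambda(x,x)$ modulo $2$. He shows that summands can be split off without changing the parity of the complement, at a cost governed by the dimension of the parity rather than by its cardinality (\cite[Thm.~3.37]{Nad}). The complement is then used to give dual vectors any prescribed value (\cite[Lem.~3.33]{Nad}).

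Borrowing his term, we take the parity of a covered surface to be the set of monodromies of its simple loops. The correction of dual vectors then has a direct analogue (Proposition \ref{witness}). The cost estimate does not, because simple loops cannot be multiplied freely and our parity need not be a group. Our estimate, Theorem \ref{full}, is the main new step. We prove it by averaging over the mapping class group orbit of the cover.

Two older ideas enter that proof. One is the random subproduct lemma of Babai, Luks and Seress (see \cite[Sec.~2.3]{Ser03}). The other is the mean square estimate behind de Finetti's theorem, whose relevance to braid group symmetry was observed by Gohm and K\"ostler \cite{GK09}. The passage from trivial handles to homological stability is a variant of the arguments of Hatcher--Vogtmann \cite{HV17} and Putman \cite{Put23}.

We do not prove the Putman--Wieland conjecture in general. Our method cannot do so, as lifts of simple closed curves do not always generate the homology of a cover (\cite{KS16,MP19}). We also do not know whether the slope in Theorem \ref{B} can be made independent of $G$. The numerical constants have not been optimised.

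\section{Preliminaries}

\subsection{Topological ingredients}

Until Section \ref{applications}, a surface $\Sigma$ is connected and oriented, with one boundary component and finitely many punctures. It comes with an interval $I\subset\partial\Sigma$, which runs from left to right and serves as the base point of $\pi_1(\Sigma)$. The group $\Mod(\Sigma)$ fixes the boundary and the punctures pointwise.

We form boundary connected sums $S\bs S'$ so that the base interval of $S$ lies to the left of that of $S'$. Then $\pi_1(S\bs S')=\pi_1(S)*\pi_1(S')$, and $\Mod(S')$ acts trivially on the first factor.

An element of $\pi_1(\Sigma)$ is \emph{positive} if it is represented by an embedded arc $x$ whose initial point $x^-\in I$ lies to the left of its end point $x^+\in I$. It is a \emph{strand} if this arc is also non-separating. Two strands $(x,y)$ form a \emph{separated pair} if they can be realised disjointly, with connected complement, and with $x^+$ to the left of $y^-$.

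\begin{lem}\label{product}
Let $x\in\pi_1(S)$ and $y\in\pi_1(S')$ be positive. Then $xy$ is positive in $S\bs S'$. If one of $x,y$ is a strand, so is $xy$. If both are, then $(x,y)$ is a separated pair.
\end{lem}
\begin{proof}
No end point lies between $x^+$ and $y^-$, so joining them gives an embedded arc. Such an arc is non-separating exactly when its class in the mod $2$ homology of the closed-up surface is non-zero. That homology group is the direct sum of those of the two summands, which gives the second claim. For the last, the complement of $x\cup y$ consists of $S\setminus x$ and $S'\setminus y$, glued along an interval.
\end{proof}

Let $T$ be a one-holed torus. Its fundamental group is free on two disjoint arcs $a,b$ whose ends appear in the order $a^-,b^-,a^+,b^+$. As $b^-$ and $a^+$ are adjacent, all three of $a$, $b$ and $ab$ are strands.

A \emph{handle} in $\Sigma$ is an isotopy class of orientation preserving embeddings $T\to\Sigma$ that meet $\partial\Sigma$ exactly in the base interval of $T$, which is mapped into $I$. Any two disjoint arcs with ends in the above order determine a handle. The change of coordinates principle (\cite[Sec.~1.3]{FM12}) gives:

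\begin{lem}\label{coordinates}
The group $\Mod(\Sigma)$ acts transitively on strands, on separated pairs, and, for each $j$, on $j$-tuples of disjoint handles listed from left to right.
\end{lem}

For $\Sigma$ of genus $g$ with $p$ punctures, we fix a splitting
$$\Sigma=T_1\bs\cdots\bs T_g\bs D_1\bs\cdots\bs D_p$$
into copies of $T$ and once-punctured discs. We write $a_i,b_i$ for the generators of $\pi_1(T_i)$ and $d_i$ for the positive generator of $\pi_1(D_i)$. We put $\Sigma_{\leq j}:=T_1\bs\cdots\bs T_j$ and denote the sum of the remaining summands by $\Sigma_{>j}$.

Epimorphisms from the fundamental group of the closed surface $\Sigma_g$ are the same as surjective markings of $\Sigma_g^1$ that kill the boundary loop, and the two notions of mapping class group orbit agree. We will need their stable classification.

\begin{theorem}[{\cite{Liv85}, see also \cite[Sec.~6]{DT06}}]\label{stable}
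Let $G$ be finite. Every class in $H_2(G;\Z)$ is of the form $\mu_*[\Sigma_g]$ for some $g$ and some epimorphism $\mu\colon\pi_1(\Sigma_g)\to G$. Two epimorphisms with the same class lie in the same orbit after sufficiently many stabilisations.
\end{theorem}

\subsection{Combinatorial ingredients}

Let $X(\Sigma,I)$ be the simplicial complex whose vertices are the handles attached to $I$, with a set of handles spanning a simplex if they can be realised disjointly. This is the complex of tethered chains of Hatcher and Vogtmann.

\begin{theorem}[{\cite[Thm.~6.5]{HV17}}]\label{HV}
For $\Sigma=\Sigma_g^1$, the complex $X(\Sigma,I)$ is $\frac{g-3}{2}$-connected.
\end{theorem}

We use the convention $\widetilde H_{-1}(\emptyset)=\Z$.

\begin{lem}\label{filter}
Let $Z$ be a simplicial complex whose vertices are divided into two classes, spanning full subcomplexes $A$ and $B$. For a simplex $\sigma$ of $B$, put $A_\sigma:=A\cap\mathrm{Link}(\sigma)$. Let $k\geq0$.
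\begin{enumerate}
\item If $\widetilde H_{k-\dim\sigma-1}(A_\sigma)=0$ for all $\sigma$, then $H_k(Z,A)=0$.
\item If $\widetilde H_k(Z)=0$, and $\widetilde H_{k-\dim\sigma}(A_\sigma)=0$ whenever $\dim\sigma\geq1$, then $\widetilde H_k(A)$ is generated by the images of the groups $\widetilde H_k(A_v)$, for $v$ a vertex of $B$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $Z_p$ consist of the simplices with at most $p+1$ vertices in $B$, so that $Z_{-1}=A$. Then
$$H_j(Z_p,Z_{p-1})\cong\bigoplus_{\dim\sigma=p}\widetilde H_{j-p-1}(A_\sigma),$$
which gives (1). Under the hypotheses of (2), both maps in
$$H_{k+1}(Z_0,A)\to H_{k+1}(Z,A)\to\widetilde H_k(A)$$
are surjective. Their composite is induced by the inclusions $A_v\subseteq A$.
\end{proof}

\section{Covers and their parity}

Let $\Sigma$ have genus $g$ and $p$ punctures. Fix a transitive right action $\rho_0$ of $\pi_1(\Sigma)$ on a set $\Omega$ with $n$ elements, or equivalently a connected cover of degree $n$.

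\begin{ddd}
The parity of a summand $S$ of $\Sigma$ is the relation
$$P(S):=\{(\omega,\omega x)\mid\omega\in\Omega,\ x\text{ a strand of }S\}\subseteq\Omega\times\Omega.$$
We call $S$ full if $P(S)=\Omega\times\Omega$. The complexity of the cover is the integer
$$m(n):=8\lceil\log_2(24n^5)\rceil\leq40\log_2n+45.$$
\end{ddd}

Thus $S$ is full if any two sheets are joined by a lift of a strand of $S$. The aim of this section is the following result.

\begin{theorem}\label{full}
Let $s\in\{2,3\}$ and suppose that $g\geq s\cdot m(n)$. There is a splitting $\Sigma=S_1\bs\cdots\bs S_s\bs S'$ in which $S_1,\dots,S_s$ are full.
\end{theorem}

Rather than move the splitting, we keep it fixed and move the action. There are only finitely many actions of $\pi_1(\Sigma)$ on $\Omega$, so the $\Mod(\Sigma)$-orbit of $\rho_0$ is finite. Let $\rho$ be a uniformly random element of this orbit. From now on $\pi_1(\Sigma)$ acts through $\rho$, and $\rho(x)$ denotes the permutation matrix of $x$.

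Let $\F_j$ be the $\Mod(\Sigma_{>j})$-orbit of $\rho$, regarded as a random variable. It determines the restriction of $\rho$ to $\pi_1(\Sigma_{\leq j})$, as well as the permutation group $\rho(\pi_1(\Sigma_{>j}))$.

\begin{lem}\label{symmetry}
Conditionally on $\F_j$, the law of $\rho(x)$ is the same for all strands $x$ of $\Sigma_{>j}$. The law of $(\rho(x),\rho(y))$ is the same for all separated pairs $(x,y)$ of $\Sigma_{>j}$. Moreover, the unconditional law of the restriction of $\rho$ to $T_{i+1}\bs\cdots\bs T_{i+j}$ does not depend on $i$.
\end{lem}
\begin{proof}
Given $\F_j$, the action $\rho$ is uniformly distributed on an orbit of $\Mod(\Sigma_{>j})$. The first two claims follow from Lemma \ref{coordinates} for $\Sigma_{>j}$, and the last from Lemma \ref{coordinates} for $\Sigma$.
\end{proof}

We first show that a single strand detects non-invariant sets.

\begin{lem}\label{escape}
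Let $j<g$, let $x$ be a strand of $\Sigma_{>j}$, and let $B\subseteq\Omega$ be a subset determined by $\F_j$. Whenever $B$ is not invariant under $\pi_1(\Sigma_{>j})$, we have
$$\Prob(Bx\neq B\mid\F_j)\geq\tfrac13.$$
\end{lem}
\begin{proof}
Consider the word
$$w:=w_{j+1}\cdots w_g\,d_1^{\epsilon_1}\cdots d_p^{\epsilon_p},$$
where the $w_i\in\{a_i,b_i,a_ib_i\}$ and $\epsilon_i\in\{0,1\}$ are chosen uniformly and independently. Every such word is a strand of $\Sigma_{>j}$ by Lemma \ref{product}. By Lemma \ref{symmetry}, it suffices to show for each fixed $\rho$ that at least a third of these words move $B$.

The stabiliser $K$ of $B$ in $\pi_1(\Sigma_{>j})$ is a proper subgroup. Consider the last summand whose fundamental group is not contained in $K$, and fix the factors of $w$ coming from all other summands. The later factors lie in $K$. Let $u$ be the product of the earlier ones.

Suppose the summand is $T_i$. If $ua_i$, $ub_i$ and $ua_ib_i$ all lay in $K$, then so would $b_i$, then $u$, and then $a_i$, a contradiction. If the summand is $D_i$, then $u$ and $ud_i$ cannot both lie in $K$. In either case, one of at most three choices moves $B$.
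\end{proof}

\begin{lem}\label{transitive}
For $j\leq g$, the probability that $\pi_1(\Sigma_{\leq j})$ is not transitive on $\Omega$ is at most $n(5/6)^j$.
\end{lem}
\begin{proof}
Let $N_j$ be the number of orbits of $\pi_1(\Sigma_{\leq j})$ if there are at least two, and $0$ otherwise. Suppose $j<g$ and $N_j\geq2$. Since $\pi_1(\Sigma)$ is transitive, none of these orbits is invariant under $\pi_1(\Sigma_{>j})$. By Lemma \ref{escape}, the number $L$ of orbits moved by $a_{j+1}$ satisfies $\E(L\mid\F_j)\geq N_j/3$.

Each moved orbit merges with at least one other, so $N_{j+1}\leq N_j-L/2$. Hence $\E N_{j+1}\leq\frac56\E N_j$, and $N_0\leq n$.
\end{proof}

We now build, out of strands on the left, a matrix that is almost invariant under strands on the right. Define random matrices by
$$M_0:=\mathrm{Id},\qquad M_{t+1}:=M_t\cdot\frac18\sum_{i=1}^{8}\rho(a_{8t+i}).$$
The matrix $M_t$ is determined by $\F_{8t}$. For $t\geq1$, it is an average of matrices $\rho(x)$ with $x$ a strand of $\Sigma_{\leq8t}$, by Lemma \ref{product}. We use the Frobenius norm, which is invariant under multiplication by permutation matrices.

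\begin{prop}\label{decay}
If $t\geq1$, $g\geq8t+10$ and $y$ is a strand of $\Sigma_{>8t}$, then
$$\E\|M_t\rho(y)-M_t\|^2\leq 2n\cdot2^{-t}.$$
\end{prop}
\begin{proof}
For $t\geq0$ put
$$\delta_t:=\E\|M_t\rho(x)-M_t\rho(x')\|^2,$$
where $(x,x')$ is a separated pair of $\Sigma_{>8t}$. By Lemma \ref{symmetry}, this does not depend on the pair. Clearly $\delta_0\leq2n$. It suffices to show that, for $g\geq8t+18$,
\begin{equation}\label{step}
\delta_{t+1}\leq\delta_t/2\quad\text{and}\quad\E\|M_{t+1}\rho(a_{8t+9})-M_{t+1}\|^2\leq\delta_t/2.
\end{equation}

Write $j:=8t$ and let $z\in\{1,a_{j+9},a_{j+10}\}$. For $1\leq i\leq8$ put
$$u_i:=M_t\rho(a_{j+i}z),\qquad v_i:=M_t\rho(a_{j+10+i}).$$
We claim that any two of these sixteen matrices have mean square distance exactly $\delta_t$. For two of the $v_i$ this is the definition. For two of the $u_i$ it follows after cancelling $\rho(z)$ on the right. For $u_i$ and $v_l$ it holds because $(a_{j+i}z,a_{j+10+l})$ is a separated pair of $\Sigma_{>j}$, by Lemma \ref{product}.

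The averages $\bar u$ of the $u_i$ and $\bar v$ of the $v_i$ satisfy the identity
$$\|\bar u-\bar v\|^2=\frac1{64}\sum_{i,l=1}^8\Big(\|u_i-v_l\|^2-\tfrac12\|u_i-u_l\|^2-\tfrac12\|v_i-v_l\|^2\Big).$$
On taking expectations, the terms with $i\neq l$ vanish and each term with $i=l$ gives $\delta_t$. As $\bar u=M_{t+1}\rho(z)$, we obtain
$$\E\|M_{t+1}\rho(z)-\bar v\|^2=\delta_t/8.$$

The matrix $\bar v$ does not depend on $z$. By the triangle inequality, any two of
$$M_{t+1},\qquad M_{t+1}\rho(a_{j+9}),\qquad M_{t+1}\rho(a_{j+10})$$
therefore have mean square distance at most $4\cdot\delta_t/8$. Since $(a_{j+9},a_{j+10})$ is a separated pair of $\Sigma_{>j+8}$, this proves \eqref{step}.
\end{proof}

The rate of decay in Proposition \ref{decay} does not depend on $n$, whereas a matrix with a zero entry is at least polynomially far from being invariant. This is where the logarithm comes from.

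\begin{proof}[Proof of Theorem \ref{full}]
Put $t:=\lceil\log_2(24n^5)\rceil$ and $m:=8t$. Note that $g\geq2m\geq8t+10$. We claim that $\Sigma_{\leq m}$ is full with probability at least $3/4$. It is certainly full if $M_t$ has no zero entry.

The surface $\Sigma_{>m}$ contains $T_{m+1}\bs\cdots\bs T_{2m}$. By Lemmas \ref{symmetry} and \ref{transitive}, the probability that $\pi_1(\Sigma_{>m})$ is not transitive is at most
$$n(5/6)^{8t}\leq n4^{-t}\leq\tfrac18.$$

Let $\mathcal Z$ be the event that $\pi_1(\Sigma_{>m})$ is transitive and $M_t$ has a zero entry. It is determined by $\F_m$. On $\mathcal Z$, let $f$ be the first row of $M_t$ containing a zero. Its entries are non-negative and sum to $1$, so the largest is at least $1/n$. When they are listed in increasing order, two consecutive ones must differ by at least $n^{-2}$. Let $B\subset\Omega$ be the set of positions above the first such gap. It is non-empty and proper, hence not invariant under $\pi_1(\Sigma_{>m})$.

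Let $y:=a_{m+1}$. If $By\neq B$, then $f\rho(y)$ and $f$ differ by at least $n^{-2}$ at a point of $By\setminus B$, and also at a point of $B\setminus By$. Lemma \ref{escape} and Proposition \ref{decay} now give
$$\Prob(\mathcal Z)\cdot\tfrac13\cdot2n^{-4}\leq\E\|M_t\rho(y)-M_t\|^2\leq2n\cdot2^{-t}.$$
Thus $\Prob(\mathcal Z)\leq3n^52^{-t}\leq\frac18$, which proves the claim.

By Lemma \ref{symmetry}, each of the first $s\leq3$ consecutive blocks of $m$ tori fails to be full with probability at most $1/4$. So all of them are full for some $\rho=\rho_0\circ\phi_*$ with $\phi\in\Mod(\Sigma)$. The image of this splitting under $\phi$ has the required property for $\rho_0$.
\end{proof}

Once the complement of a curve is full, we can correct the monodromy of a dual curve, as in \cite[Lem.~3.33]{Nad}.

\begin{prop}\label{witness}
If $G$ is finite, then $c(G)\leq2m(|G|)\leq80\log_2|G|+90$.
\end{prop}
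\begin{proof}
Let $\mu$ be a $G$-marking of genus $g\geq2m(|G|)$, and let $\Omega$ be its image, with the action by right multiplication. Theorem \ref{full} gives a splitting $S_1\bs S_2\bs S'$ in which every element of $\Omega$ is the value of $\mu$ on a strand of $S_1$, and also on a strand of $S_2$.

Choose a strand $a$ of $S_1$ with $\mu(a)=1$. By Lemma \ref{coordinates}, there is a disjoint arc $b$ in $S_1$ such that the ends appear in the order $a^-,b^-,a^+,b^+$. Choose a strand $z$ of $S_2$ with $\mu(z)=\mu(b)^{-1}$. Joining $b^+$ to $z^-$ gives an embedded arc $bz$, disjoint from $a$, with the same pattern of ends. So $a$ and $bz$ determine a handle on which $\mu$ is trivial. By Lemma \ref{coordinates}, a mapping class carries it to $T_1$.
\end{proof}

\begin{prop}\label{extension}
If $N$ is a normal subgroup of $G$, then $c(G)\leq c(N)+c(G/N)$. If $G$ is cyclic, then $c(G)=2$. In particular, $c(G)$ is finite for every virtually polycyclic group.
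\end{prop}
\begin{proof}
In genus at least $c(N)+c(G/N)$, we can successively split off $c(N)$ handles that are trivial for the induced $G/N$-marking. On their sum the marking takes values in $N$, so this sum contains a trivial handle.

A marking with values in a cyclic group factors through the intersection number with some non-separating simple closed curve. If $g\geq2$, there is a handle disjoint from that curve. Finally, a virtually polycyclic group has a polycyclic normal subgroup of finite index.
\end{proof}

\section{Connectivity of the complex of trivial handles}

In this section, $G$ is any group with $c:=c(G)<\infty$, and surfaces have no punctures. Given a $G$-marking $\mu$ of $\Sigma$, let $Y(\Sigma,I)\subseteq X(\Sigma,I)$ be the full subcomplex on the handles on which $\mu$ is trivial. This condition does not depend on the base point, so it also makes sense in subsurfaces. Put
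$$g_k:=(c+1)(k+2)-1\qquad(k\geq-1).$$

\begin{theorem}\label{acyclic}
For every $G$-marking of genus $g\geq g_k$, we have $\widetilde H_k(Y(\Sigma,I))=0$.
\end{theorem}
\begin{proof}
We induct on $k$. As $g_{-1}=c$, the case $k=-1$ is the definition of $c$. Let $k\geq0$, and choose a second interval $J\subset\partial\Sigma$ disjoint from $I$. For a family $\sigma$ of disjoint handles, we write $\Sigma\setminus\sigma$ for the surface obtained by cutting them off.

We claim that if $g\geq g_k-c+1$, then $\widetilde H_k(Y(\Sigma,I))$ is generated by the images of the groups $\widetilde H_k(Y(\Sigma\setminus v,I))$, where $v$ runs over all handles attached to $J$.

To see this, let $Z$ be the complex of disjoint families consisting of trivial handles attached to $I$ and arbitrary handles attached to $J$. It contains $Y:=Y(\Sigma,I)$ and $X:=X(\Sigma,J)$ as complementary full subcomplexes. Note that $g\geq(c+1)(k+1)+1\geq2k+3$.

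For a $p$-simplex $\tau$ of $Y$, the complex $X_\tau=X(\Sigma\setminus\tau,J)$ is $\frac{g-p-4}{2}$-connected by Theorem \ref{HV}, and $k-p-1\leq\frac{g-p-4}{2}$. Hence $H_k(Z,X)=0$ by Lemma \ref{filter}(1). Since $\widetilde H_k(X)=0$, we get $\widetilde H_k(Z)=0$.

For a $p$-simplex $\sigma$ of $X$ with $1\leq p\leq k+1$, the surface $\Sigma\setminus\sigma$ has genus
$$g-p-1\geq g_k-c-p\geq g_{k-p}.$$
So $Y_\sigma=Y(\Sigma\setminus\sigma,I)$ has vanishing $\widetilde H_{k-p}$ by induction. The claim follows from Lemma \ref{filter}(2).

Now let $g\geq g_k$. We apply the claim $c$ times, in genus $g,g-1,\dots,g-c+1$, each time replacing $J$ by a subinterval that misses the handles already removed. This shows that $\widetilde H_k(Y(\Sigma,I))$ is generated by the images of the groups $\widetilde H_k(Y(\Sigma\setminus\sigma,I))$, where $\sigma$ is a family of $c$ disjoint handles attached to $J$.

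A thin neighbourhood of $J\cup\sigma$ has genus $c$, so it contains a trivial handle attached to $J$. Slide its attaching interval along $\partial\Sigma$ until it just enters $I$. The resulting vertex of $Y(\Sigma,I)$ is joined to every simplex of $Y(\Sigma\setminus\sigma,I)$. The inclusion of this subcomplex is therefore null-homotopic, and all the images above vanish.
\end{proof}

\begin{kor}\label{orbits}
If $g\geq g_0+p$, then $\Gamma(\mu)$ acts transitively on the $p$-simplices of $Y(\Sigma,I)$. If $\mu$ and $\nu$ are markings of genus at least $2c$, and $\mu^+$ and $\nu^+$ lie in the same orbit, then so do $\mu$ and $\nu$.
\end{kor}
\begin{proof}
Two disjoint trivial handles lie in a summand of genus two on which $\mu$ is trivial. A mapping class supported there preserves $\mu$, and by Lemma \ref{coordinates} one such mapping class carries the first handle to the second. For $g\geq g_0$ the complex $Y(\Sigma,I)$ is connected, so $\Gamma(\mu)$ is transitive on vertices. For $p$-simplices, match the leftmost handles and apply induction to the complement.

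For the second assertion, note that $g_0=2c+1$. By transitivity on vertices, we can modify a mapping class carrying $\mu^+$ to $\nu^+$ so that it fixes the added handle. It then restricts to a mapping class carrying $\mu$ to $\nu$.
\end{proof}

We now run the usual spectral sequence argument, as in \cite{HV17}.

\begin{proof}[Proof of Theorem \ref{B}]
By the definition of $c$, any marking of genus at least $c-1$ belongs, up to the mapping class group action, to a sequence $(\mu_j)_{j\geq c-1}$ with $\mu_j$ of genus $j$ and $\mu_{j+1}=\mu_j^+$. We add the new handle on the left, and put $\Gamma_j:=\Gamma(\mu_j)$. We show by induction on $k$ that $H_k(\Gamma_{j-1})\to H_k(\Gamma_j)$ is an isomorphism for $j\geq g_k+2$.

The action of $\Gamma_j$ on the augmented chain complex of $Y(\Sigma_j^1,I)$ gives a spectral sequence $E^r_{p,q}$, with $p\geq-1$. By Theorem \ref{acyclic}, $E^\infty_{p,q}=0$ for $p+q\leq k$.

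For $p\leq k+2$ we have $j\geq g_0+p$, so there is a single orbit of $p$-simplices. It is represented by $\{T_1,\dots,T_{p+1}\}$, whose stabiliser is $\Gamma_{j-p-1}$ and fixes each vertex. Hence
$$E^1_{p,q}=H_q(\Gamma_{j-p-1})\qquad(p\leq k+2).$$
Each face of this simplex is carried to the standard one by a mapping class supported in $T_1\bs\cdots\bs T_{p+1}$. Such a class preserves $\mu_j$ and commutes with $\Gamma_{j-p-1}$. So $d^1\colon E^1_{p,q}\to E^1_{p-1,q}$ is the stabilisation map for even $p$, and is zero for odd $p$.

Let $q<k$ and $p\leq k+2-q$. As $c\geq2$, we have
$$j-p\geq g_k-(k-q)=g_q+c(k-q)\geq g_q+2.$$
The stabilisation maps in this part of the $q$-th row are therefore isomorphisms by induction. It follows that $E^2_{p,q}=0$ for $q<k$ and $p+q\leq k+1$.

No higher differential can then affect $E^2_{-1,k}$ or $E^2_{0,k}$, so both groups vanish. They are the cokernel and the kernel of $H_k(\Gamma_{j-1})\to H_k(\Gamma_j)$. The last sentence of the theorem follows from Proposition \ref{witness}.
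\end{proof}

\section{Applications}\label{applications}

We begin with the classification of $G$-covers.

\begin{proof}[Proof of Theorem \ref{A}]
Part (1) is Proposition \ref{witness}. For (2), the hypothesis implies $g\geq2c(G)$. Two epimorphisms with the same class lie in one orbit after stabilisation, by Theorem \ref{stable}. They are then in one orbit already, by repeated use of Corollary \ref{orbits}.

Any class in $H_2(G;\Z)$ is realised by an epimorphism in some genus. Adding or removing trivial handles changes neither the image nor the class, and by these moves we can reach genus $g$. The final sentence of the theorem is the content of the next example.
\end{proof}

\begin{ex}
Let $G=(\Z/2)^r$. Consider the marking of genus $r$ that sends $a_1,\dots,a_r$ to a basis and kills every $b_i$. Its kernel on mod $2$ homology is isotropic, so it has no trivial handle. Thus $c(G)>r$.

If $\mu\colon\pi_1(\Sigma_g)\to G$ is an epimorphism with $\mu_*[\Sigma_g]=0$, then $\mu^*$ embeds $H^1(G;\Z/2)$ as an isotropic subspace of $H^1(\Sigma_g;\Z/2)$. So the zero class is not realised when $g<r$.
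\end{ex}

Livingston \cite{Liv00} asked for the least order of a finite group $G$ that receives a homomorphism from $\pi_1(\Sigma_g)$ with no essential simple loop in its kernel. He constructed examples of order $g^{2g+1}$. The pigeonhole principle gives a lower bound linear in $g$, which Theorem \ref{A}(1) improves as follows.

\begin{kor}\label{livingston}
If the kernel of a homomorphism from $\pi_1(\Sigma_g)$ to a finite group $G$ contains no non-separating simple loop, then $|G|>2^{(g-90)/80}$.
\end{kor}

For non-separating loops this is the correct order of growth, as the map to $H_1(\Sigma_g;\Z/2)$ shows. For Livingston's original question, a factor of $\log g$ in the exponent remains undetermined.

We turn to the homology of covers.

\begin{proof}[Proof of Theorem \ref{C}]
Remove the branch points and an open disc from $S$, and treat any original boundary components as punctures. This gives a surface $\Sigma$ as in Section 2. The restricted cover $\widetilde\Sigma$ is connected, and $H_1(\widetilde\Sigma;\Z)$ surjects onto $H_1(\widetilde S;\Z)$. Let $\Omega$ be the set of sheets, and let $A$ be the quotient of $H_1(\widetilde\Sigma;\Z)$ by the classes of the closed lifts of strands. We will show that $A=0$.

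Represent the quotient map by an $A$-valued $1$-cocycle, and let $\xi(\omega,x)$ be its value on the lift of $x\in\pi_1(\Sigma)$ starting at $\omega$. Then
$$\xi(\omega,xy)=\xi(\omega,x)+\xi(\omega x,y),$$
and $\xi(\omega,x)=0$ whenever $x$ is a strand with $\omega x=\omega$.

As $g\geq3m(n)$, Theorem \ref{full} gives a splitting $\Sigma=S_1\bs S_2\bs S_3\bs S'$ with $S_1,S_2,S_3$ full. Fix a sheet $\omega_0$. For each $\omega$, choose a strand $x_\omega$ of $S_1$ with $\omega_0x_\omega=\omega$, and a strand $z_\omega$ of $S_3$ with $\omega z_\omega=\omega_0$. Put $\varphi(\omega):=\xi(\omega_0,x_\omega)$. The strand $x_\omega z_\omega$ fixes $\omega_0$, so $\xi(\omega,z_\omega)=-\varphi(\omega)$.

Let $y$ be a positive element of $\pi_1(S_2)$. Then $x_\omega\,y\,z_{\omega y}$ is a strand fixing $\omega_0$, and therefore
\begin{equation}\label{coboundary}
\xi(\omega,y)=\varphi(\omega y)-\varphi(\omega).
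\end{equation}
Next, let $y$ be a positive element in one of the other three summands. Choose a strand $y'$ of $S_2$ that carries $\omega y$ to $\omega$. Either $yy'$ is a strand fixing $\omega$, or $y'y$ is a strand fixing $\omega y$. In both cases $\xi(\omega,y)=-\xi(\omega y,y')$, so \eqref{coboundary} holds for $y$ as well.

The positive elements of the summands generate $\pi_1(\Sigma)$, so \eqref{coboundary} holds for all $y$. Hence $\xi$ vanishes on every closed loop, and $A=0$. This proves the first assertion.

The second follows by a standard argument. Let $S$ be closed, and suppose that $v\in H_1(\widetilde S;\mathbb Q)$ has a finite orbit. Let $\gamma$ be a simple closed curve in $S$ that avoids the branch points, and let $\gamma_1,\dots,\gamma_l$ be the components of its preimage. Some power of the Dehn twist about $\gamma$ lifts to a multitwist $\prod_i T_{\gamma_i}^{e_i}$, with all $e_i>0$, that fixes $v$. This means that
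$$\sum_ie_i\langle\gamma_i,v\rangle[\gamma_i]=0.$$
Pairing with $v$ gives $\sum_ie_i\langle\gamma_i,v\rangle^2=0$, so every $\langle\gamma_i,v\rangle$ vanishes. By the first assertion, $v$ is orthogonal to all of $H_1(\widetilde S;\mathbb Q)$. Thus $v=0$.
\end{proof}

For Galois covers, a theorem of Looijenga gives more.

\begin{kor}\label{arithmetic}
Let a finite group $G$ act faithfully by orientation preserving diffeomorphisms on a closed connected surface $\widetilde S$. Suppose that $\widetilde S/G$ has genus $g\geq80\log_2|G|+91$. Then the image of the centraliser of $G$ in $\mathrm{Diff}^+(\widetilde S)$ has finite index in the centraliser of $G$ in $\mathrm{Sp}(H_1(\widetilde S;\Z))$.
\end{kor}
\begin{proof}
Looijenga \cite{Loo} proves this conclusion whenever the cover $\widetilde S\to\widetilde S/G$ is trivial over a compact subsurface of genus two with connected boundary that avoids the branch points. Choose a copy of $\Sigma_g^1$ in the complement of the branch points. Since $g\geq c(G)+1$, we can split two trivial handles off it, and their sum is such a subsurface.
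\end{proof}

\begin{thebibliography}{GLLM15}
\bibitem[DT06]{DT06} N. Dunfield and W. Thurston, \emph{Finite covers of random 3-manifolds}, Invent. Math. 166 (2006).
\bibitem[FM12]{FM12} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.
\bibitem[GK09]{GK09} R. Gohm and C. K\"ostler, \emph{Noncommutative independence from the braid group $B_\infty$}, Comm. Math. Phys. 289 (2009).
\bibitem[GLLM15]{GLLM15} F. Grunewald, M. Larsen, A. Lubotzky and J. Malestein, \emph{Arithmetic quotients of the mapping class group}, Geom. Funct. Anal. 25 (2015).
\bibitem[HV17]{HV17} A. Hatcher and K. Vogtmann, \emph{Tethers and homology stability for surfaces}, Algebr. Geom. Topol. 17 (2017).
\bibitem[KS16]{KS16} T. Koberda and R. Santharoubane, \emph{Quotients of surface groups and homology of finite covers via quantum representations}, Invent. Math. 206 (2016).
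\bibitem[LL24]{LL24} A. Landesman and D. Litt, \emph{Canonical representations of surface groups}, Ann. of Math. 199 (2024).
\bibitem[Liv85]{Liv85} C. Livingston, \emph{Stabilizing surface symmetries}, Michigan Math. J. 32 (1985).
\bibitem[Liv00]{Liv00} C. Livingston, \emph{Maps of surface groups to finite groups with no simple loops in the kernel}, J. Knot Theory Ramifications 9 (2000).
\bibitem[Loo25]{Loo} E. Looijenga, \emph{Arithmetic representations of mapping class groups}, Algebr. Geom. Topol. 25 (2025).
\bibitem[MP19]{MP19} J. Malestein and A. Putman, \emph{Simple closed curves, finite covers of surfaces, and power subgroups of $\mathrm{Out}(F_n)$}, Duke Math. J. 168 (2019).
\bibitem[MT24]{MT24} V. Markovi\'c and O. To\v{s}i\'c, \emph{Second variation of the Hodge norm and higher Prym representations}, J. Topol. 17 (2024).
\bibitem[Nad25]{Nad} V. Nadig, \emph{Homological stability for automorphisms of symmetric bilinear forms}, arXiv preprint, 2025.
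\bibitem[Put23]{Put23} A. Putman, \emph{Partial Torelli groups and homological stability}, Algebr. Geom. Topol. 23 (2023).
\bibitem[PW13]{PW13} A. Putman and B. Wieland, \emph{Abelian quotients of subgroups of the mapping class group and higher Prym representations}, J. London Math. Soc. 88 (2013).
\bibitem[Ser03]{Ser03} \'A. Seress, \emph{Permutation group algorithms}, Cambridge University Press, 2003.
\end{thebibliography}
\end{document}
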